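\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,times}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\G}{\boldsymbol{G}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Barr}{\mathrm{Bar}}
\newcommand{\Po}{\mathtt{Poisson}}
\newcommand{\Tmix}{\mathrm{T}_{\rm mix}}
\newcommand{\brec}{\beta_{\rm rec}}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\sgn}{sgn}

\title{Diluted Spin-Glasses mix exponentially slowly\\ beyond the reconstruction threshold}
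\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Glauber dynamics for the 2-spin model on the random graph $\G(n,d/n)$ is conjectured to mix rapidly up to the reconstruction threshold $\brec$, defined by $d\cdot\E[\tanh^2(\brec J)]=1$, where $J$ is an edge coupling. We prove that rapid mixing fails everywhere beyond this point. For every $d>1$ and every $\beta>\brec$, the mixing time is $\exp(\Theta(n))$ with high probability. The result holds for Gaussian couplings, for the Viana--Bray model, and for every symmetric coupling distribution of finite variance.

We show that the Gibbs distribution has exponentially many disjoint traps, each surrounded by a free energy barrier of linear height and linear width. Hence, the lower bound extends to all chains that update at most $cn$ spins per step, and to small external fields.

The proof needs no description of the Gibbs distribution in the spin-glass phase. It uses vertices of large constant degree as a memory. A failure of replica symmetry allows these vertices to retain a constant fraction of all their possible spin assignments, and among these assignments we find exponentially many that give rise to traps.
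\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Spin-glasses on sparse random graphs are a basic test case for the idea that phase transitions govern the running time of sampling algorithms. They have a single explicit critical temperature, and local Markov chains are expected to be efficient on one side of it and inefficient on the other. In this work we establish the second half of this picture.

Let $J$ be a symmetric random variable with $\E[J^2]<\infty$. Draw the random graph $\G(n,d/n)$ on $V_n=\{1,\ldots,n\}$, where $d$ is fixed, and give each edge $e$ an independent copy $J_e$ of $J$. For inverse temperature $\beta>0$ and external field $h\in\mathbb{R}^{V_n}$, consider the Gibbs distribution
\begin{align}\label{eq:Gibbs}
\mu_{\beta,h}(\sigma)&\propto\exp\Big(\beta\sum\nolimits_{e=\{u,v\}}J_e\,\sigma_u\sigma_v+\sum\nolimits_v h_v\sigma_v\Big), & \sigma\in\{\pm1\}^{V_n}.
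\end{align}
Standard Gaussian couplings give the {\em 2-spin model}, while uniform $\pm1$ couplings give the {\em Viana--Bray model} \cite{VB}. A step of {\em Glauber dynamics} picks a uniformly random vertex and resamples its spin given all the others. The mixing time $\Tmix$ is the number of steps after which the chain is within total variation distance $1/(2e)$ of \eqref{eq:Gibbs}, for the worst initial configuration.

The {\em reconstruction threshold} $\brec=\brec(d)$ is the solution of
\begin{align*}
d\cdot\E\big[\tanh^2(\brec J)\big]=1,
\end{align*}
see \cite{GT,EZ23}. If there is no solution, we set $\brec=\infty$. For Gaussian and $\pm1$ couplings, $\brec$ is finite exactly when $d>1$, and $\brec\sim 1/\sqrt d$ for large $d$.

Efthymiou and Zampetakis \cite{EZ26} prove polynomial mixing for the 2-spin model when $d$ is large and $\beta\le 1/(4\sqrt d)$. They record the folklore conjecture that the range of rapid mixing reaches $\brec$. This raises the question of whether $\brec$ is a dynamical threshold at all. Reconstruction is a property of a tree, and by itself it gives no bottleneck on the graph. Our main result answers the question at every degree.

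\begin{theorem}\label{thm:Main}
For any symmetric $J$ with $\E[J^2]<\infty$, any $d>1$ and any $\beta>\brec(d)$, there is $c>0$ such that the following is true:

With probability $1-O(1/n)$ over the graph and the couplings, for every field $h$ with $\|h\|_1\le cn$, Glauber dynamics for $\mu_{\beta,h}$ has mixing time $\Tmix\ge e^{cn}$.
\end{theorem}

The field may depend on the instance, and $h=0$ is the main case. Comparison with the uniform distribution gives $\Tmix\le e^{O(n)}$ with high probability, so the order of the exponent is optimal.

Theorem \ref{thm:Main} is a consequence of a geometric statement. For $T\subseteq\{\pm1\}^{V_n}$, let $\partial_rT$ be the set of configurations outside $T$ that are within Hamming distance $r$ of $T$.

\begin{theorem}\label{thm:Traps}
For $J$, $d$ and $\beta$ as in Theorem \ref{thm:Main}, there is $c>0$ such that the following is true:

With probability $1-O(1/n)$, there are $M\ge e^{cn}$ non-empty sets $T_1,\ldots,T_M\subseteq\{\pm1\}^{V_n}$ such that the sets $T_i\cup\partial_{cn}T_i$ are pairwise disjoint and
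\begin{align*}
\mu_{\beta,0}(\partial_{cn}T_i)&\le e^{-cn}\cdot\mu_{\beta,0}(T_i), & 1\le i\le M.
\end{align*}
\end{theorem}

Thus, every chain that preserves $\mu_{\beta,0}$ and changes at most $cn$ spins per step mixes exponentially slowly. If the chain is reversible, it has at least $e^{cn}$ eigenvalues in $[1-e^{-cn},1]$. In particular, the slowdown is not an effect of the symmetry $\sigma\mapsto-\sigma$.

Our results concern worst-case initial configurations, and the constant $c$ that we obtain is very small. We make no claim about $\beta\le\brec$, or about the dynamics from a random start.

\subsubsection*{Related Work:}
For spin-glasses on $\G(n,d/n)$, rapid mixing was shown for $\beta=O(1/d)$ in \cite{EZ24}. Liu, Mohanty, Rajaraman and Wu \cite{LMRW} reached $\beta$ of order $1/\sqrt d$ for $\pm1$ couplings, and \cite{EZ26} improved the constant and allowed Gaussian couplings. The lower bound noted in \cite{EZ26} is $n\exp(\Omega(\sqrt{\log n}))$, and it comes from small subgraphs. We are not aware of an earlier superpolynomial lower bound for these models when $\beta$ is close to $\brec$, for any value of $d$.

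For the closely related antiferromagnetic Ising model on random regular graphs, Bencs, Huang, Lee, Liu and Regts \cite{BHLLR} and Chen, Wang and Zhang \cite{CWZ} give counting algorithms up to the reconstruction threshold. The conjecture that the dynamical transition occurs at this point is discussed in \cite{BHLLR}. Huang, Perkins and Potechin \cite{HPP} rule out {\em stable} sampling algorithms for the antiferromagnet at large degree and low temperature, by comparison with the Sherrington--Kirkpatrick (SK) model.

In the SK model the critical point is $\beta=1$, and a spectral gap for all $\beta<1$ is proved in \cite{OAIgap}. Ben Arous and Jagannath \cite{BJ} give sufficient conditions for exponentially slow mixing of mean-field models. Sellke \cite{Sellke} proves exponentially slow mixing of the SK model for sufficiently large $\beta$, using the gapped states of \cite{MSS,DGZ}. For every $\beta>1$, the preprint \cite{OAIslow} gives a lower bound of $\exp(n^{1/10000})$, which holds even from typical equilibrium configurations. At a fixed degree, comparison with the SK model has errors that are linear in $n$, so these results do not locate the transition of the diluted model.

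\subsubsection*{The role of high-degree vertices:}
Upper bounds on the mixing time on $\G(n,d/n)$ have to neutralise the vertices of high degree \cite{EZ26,LMRW}. Our lower bound makes use of them, although it only needs degrees that are bounded independently of $n$. In fact, by Fact \ref{fact:Bar} below, Theorem \ref{thm:Traps} remains true, with probability $1-o(1)$, after we delete all edges with $|J_e|>K$ and all edges at vertices of degree greater than $K$, for a large constant $K$.

\subsection*{Notation}
From now on, $d$, $\beta>\brec$ and the law of $J$ are fixed. We set $\theta_e=\tanh(\beta J_e)$ and $\ell_e=-\log(1-|\theta_e|)\le2\beta|J_e|$. Then $|\log(1+\theta_ex)|\le\ell_e$ for $|x|\le1$. For a multigraph $G=(V,E)$ with couplings, let
\begin{align*}
Z(G)=2^{-|V|}\sum\nolimits_{\sigma\in\{\pm1\}^V}\ \prod\nolimits_{e=\{u,v\}\in E}(1+\theta_e\sigma_u\sigma_v),
\end{align*}
and let $\mu_G$ be the corresponding zero-field Gibbs distribution. We write $\G_n$ for the multigraph on $V_n$ with $\Po(dn/2)$ edges, whose endpoints are independent and uniform. Hamming distance is denoted by $\dist$, and ``w.h.p.'' means with probability $1-o(1)$.

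\section{Approach}

This section is an informal outline, and the proofs do not rely on it.

Just above $\brec$, each spin fluctuates almost freely, so we cannot expect to build a trap around a local minimum of the energy. The equilibrium states are predicted to be only marginally stable, and they have no explicit description. We construct the traps in two steps. First, we find exponentially many regions in which the free energy is nearly maximal locally. Then, we use some spare randomness to make some of them strict local maxima.

\subsection*{Two responses to a random field:}
Let $\nu$ be a distribution on $\{\pm1\}^N$ with mean vector $y$, and write $|y|^2=N^{-1}\sum_iy_i^2$. Multiplying $\nu$ by a factor $1\pm wz_i$, with a random sign and a random site, lowers the expected logarithm of the total mass by about $w^2|y|^2/2$. Let $\bar q$ be the typical value of $|y|^2$ for the Gibbs distribution.

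If distant spins are correlated, then conditioning on one spin produces a mean vector $x$ with $|x|^2>\bar q$. The half-space in which the overlap with $x$ is at least about $|x|^2$ has substantial mass, and {\em every} distribution on it has $|y|^2>\bar q$. Hence, new random fields lower the mass of the half-space faster than they lower the total mass. This is a version of the gap between the two susceptibilities of a spin-glass \cite{MPV}. Describing a state by a region around its mean vector follows Subag's approach to the TAP free energy \cite{Subag}.

\subsection*{Contribution 1: Hubs as a memory}
Take $k\approx\varepsilon n$ vertices, the {\em hubs}, each of which is joined to the rest of the graph by many weak edges. An assignment $s\in\{\pm1\}^k$ to the hubs acts as a random field, and it selects a half-space as above. Flipping $j$ hubs amounts to removing some fields and adding fresh ones. By the gap between the two responses, this lowers the mass of the half-space by a factor $\exp(-\Omega(w^2Dj))$, where $D$ is the number of weak edges per hub. For large $D$, this outweighs the number of ways to choose the hubs. So, inside the half-space, the hubs stay close to $s$. By sign symmetry, all $2^k$ assignments have the same chance of behaving in this way.

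\subsection*{Contribution 2: From many plateaus to many traps}
Each hub has one more weak edge, which we have not yet revealed. If these spare edges were slightly biased towards $(s,x)$, they would favour the interior of the half-space over its boundary by an exponential factor. There are so many choices of $s$ that unbiased edges have this effect for some of them. We prove this by planting, in the spirit of \cite{AC}, combined with Frieze's idea of repairing a weak second moment bound by concentration \cite{Frieze}.

\subsection*{Where the threshold enters:}
We need distant spins to remain correlated even after the fields have broken the symmetry $\sigma\mapsto-\sigma$. Otherwise, a cavity computation would give a replica symmetric value for the free energy. We exclude this for every $\beta>\brec$ by means of the one-step bound of Franz--Leone and Panchenko--Talagrand \cite{FL,PT}. This is the only place where the value of $\beta$ matters.

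\section{Slow Mixing using Barriers}

\begin{definition}[Barrier]
Let $\mu$ be a distribution with full support on a discrete cube, and let $M\ge2$ and $r\ge1$. We set
\begin{align*}
\Barr_{M,r}(\mu)=\max\Big\{0,\ \max_{\{T_i\}}\ \min_i\ \log\frac{\mu(T_i)}{\mu(\partial_rT_i)}\Big\},
\end{align*}
where $\{T_i\}$ ranges over the families of at least $M$ non-empty sets for which the sets $T_i\cup\partial_rT_i$ are pairwise disjoint.
\end{definition}

\begin{fact}\label{fact:Bar}
The quantity $\Barr_{M,r}(\mu)$ is non-increasing in $M$ and $r$. Furthermore,
\begin{enumerate}[(a)]
\item if $\mu'\propto e^f\mu$, then $|\Barr_{M,r}(\mu')-\Barr_{M,r}(\mu)|\le2\|f\|_\infty$,
\item if $\mu'$ is the marginal of $\mu$ on some of the coordinates, then $\Barr_{M,r}(\mu')\le\Barr_{M,r}(\mu)$.
\end{enumerate}
\end{fact}

These properties are immediate from the definition. For (b), take the preimages of the sets $T_i$. The main technical result of the paper is the following.

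\begin{theorem}[Bound for the barrier]\label{thm:Bar}
There is $c_0>0$ such that, for all large $n$, $M=e^{c_0n}$ and $r=c_0n$, we have $\E[\Barr_{M,r}(\mu_{\G_n})]\ge c_0n$.
\end{theorem}

We prove Theorem \ref{thm:Bar} in Section \ref{sec:Bar}.

\begin{proof}[Proof of Theorems \ref{thm:Traps} and \ref{thm:Main}]
We can couple $\G_n$ and $\G(n,d/n)$ so that they differ in $O(1)$ edges in expectation. By Fact \ref{fact:Bar}(a), the expected barrier of $\mu_{\beta,0}$ is at least $c_0n-O(1)$. By the same fact and the Efron--Stein inequality, applied to the pairs of vertices, its variance is $O(n)$. Chebyshev's inequality gives Theorem \ref{thm:Traps} with $c=c_0/2$.

Now let $\|h\|_1\le cn/4$ and $\mu=\mu_{\beta,h}$. One of the sets $T=T_i$ has $\mu(T)\le1/2$, and it satisfies $\mu(\partial_{cn}T)\le e^{-cn/2}\mu(T)$. Let $(X_t)$ be a chain that preserves $\mu$ and changes at most $cn$ spins per step, started from $\mu(\cdot\mid T)$. The law of $X_t$ is at most $\mu/\mu(T)$ pointwise, and the chain can only leave $T$ through $\partial_{cn}T$. Hence $\Pr[X_t\notin T]\le te^{-cn/2}$. For $t\le e^{cn/2}/4$, the law of $X_t$ is at distance at least $1/4>1/(2e)$ from $\mu$. By convexity, the same holds for some fixed initial configuration. Theorem \ref{thm:Main} follows by decreasing $c$.
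\end{proof}

For a reversible chain of this kind and $h=0$, there are no transitions between different sets $T_i$. Thus, every function in the span of their indicators has Dirichlet form at most $e^{-cn}$ times its squared norm. This proves the claim about eigenvalues in the introduction.

\section{Hubs \& the Pinned Model}\label{sec:Hubs}

The construction has four parameters, which we choose in the order
\begin{align*}
\delta\ \text{(small)},\qquad w\ \text{(small)},\qquad D\ \text{(a large integer)},\qquad\alpha\ \text{(small)},
\end{align*}
before we let $n\to\infty$. We always have $w\le1/10$ and $D\ge2$. The letter $C$ denotes constants that may depend on the model and on $\delta,w,D$, {\em but not on $\alpha$}. Terms $o(\cdot)$ may depend on all four parameters.

Call $w$ {\em admissible} if there are an integer $L\ge1$ and an interval $I\subset(0,1)$ such that $\Pr[|\theta_e|\in I]>0$ and every product of $L$ numbers from $I$ lies in $[w-w^2,w]$. There are arbitrarily small admissible $w$. Indeed, take $t\in(0,1)$ in the support of $|\theta_e|$, a large $L$, the value $w=t^L(1+t^L/2)$, and a short open interval $I$ around $t$. For each admissible $w$ we fix such $L$ and $I$.

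\subsubsection*{Hubs:}
{\em Mark} each vertex of $\G_n$ independently with probability $\alpha$. Let $U$ be the set of unmarked vertices, $N=|U|$ and $\Omega=\{\pm1\}^U$.

\begin{definition}[Hub]
A {\em leg} of a marked vertex $v$ is a path with $L$ edges from $v$ to a vertex of $U$, such that all inner vertices are marked and have degree $2$, and all edges have $|\theta_e|\in I$. A {\em hub} is a marked vertex of degree $D+1$, each of whose edges starts a leg.
\end{definition}

Let $k$ be the number of hubs, which we identify with $1,\ldots,k$, and let $m=Dk$. By the local convergence of $\G_n$ to the Poisson Galton--Watson tree, $k/n$ converges in $L^1$ to a constant $\varepsilon$ with $0<\varepsilon\le\alpha$.

Number the legs of each hub $0,1,\ldots,D$ in a random order. Leg $0$ is the {\em spare} leg, and the others are the {\em main} legs. For leg $a$ of hub $v$, let $i_{v,a}\in U$ be its endpoint, and let $\theta_{v,a}$ be the product of the $\theta_e$ along it. Let $\G_n^-$ be obtained by deleting the hubs and the inner vertices of their legs, and let $\lambda$ be the marginal of $\mu_{\G_n^-}$ on $U$. We have
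\begin{align}\label{eq:series}
\tfrac12\sum\nolimits_{\tau=\pm1}(1+\theta\sigma\tau)(1+\theta'\tau\sigma')=1+\theta\theta'\sigma\sigma'.
\end{align}
Therefore, the marginal of $\mu_{\G_n}$ on the hubs and $U$ is
\begin{align}\label{eq:hatmu}
\widehat\mu(s,z)&\propto\lambda(z)\prod_{v=1}^k\prod_{a=0}^D\big(1+\theta_{v,a}\,s_v\,z_{i_{v,a}}\big), & s\in\{\pm1\}^k,\ z\in\Omega.
\end{align}

Let $\cF$ be the $\sigma$-algebra generated by the marks, the hubs, the inner vertices of their numbered legs, and $\G_n^-$ with its couplings. It determines $U$, $k$ and $\lambda$. We may change the endpoints of the legs within $U$, and change their couplings subject to $|\theta_e|\in I$, without affecting any of these data. This gives the following.

\begin{fact}\label{fact:legs}
Given $\cF$, the pairs $(\theta_{v,a},i_{v,a})$ are i.i.d. The endpoint $i_{v,a}$ is uniform in $U$ and independent of $\theta_{v,a}$. The law of $\theta_{v,a}$ is symmetric, and $w-w^2\le|\theta_{v,a}|\le w$.
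\end{fact}

\subsubsection*{The pinned model:}
List the main legs in a uniformly random order as $(\theta_j,i_j)_{j\le m}$. For $R\subseteq\{1,\ldots,m\}$ and $A\subseteq\Omega$, put
\begin{align*}
W^R(A)=\sum\nolimits_{z\in A}\lambda(z)\prod\nolimits_{j\in R}(1+\theta_jz_{i_j}).
\end{align*}
We omit $R$ when it contains all the indices. For $\rho\in[0,1]$, let $R_\rho$ contain each index independently with probability $\rho$. We call these legs {\em active}, and we define
\begin{align*}
Z_\rho=Z(\G_n^-)\cdot W^{R_\rho}(\Omega),\qquad \mu_\rho=W^{R_\rho}(\cdot)/W^{R_\rho}(\Omega),\qquad F_n(\rho)=\E[\log Z_\rho].
\end{align*}
In words, the hubs are pinned to $+1$ and only their active legs are kept.

\begin{lemma}\label{lem:Lip}
We have $|\log Z_\rho-\log Z(\G_n)|\le Ck$. Adding an edge $e$ to the graph changes $\log Z_\rho$ by at most $\ell_e+C$. Also, $\Var(\log Z_\rho)\le Cn$.
\end{lemma}

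\begin{proof}
Give each edge two independent uniform labels, and let the labels on the first edges of the legs decide their numbering and their activity. Whether or not a hub is pinned, it multiplies the weight of each configuration of the other spins by a factor between $e^{-2w(D+1)}$ and $e^{2w(D+1)}$. This proves the first claim. Adding an edge creates or destroys at most four hubs, and it leaves the legs of the other hubs unchanged. This proves the second claim. Similarly, changing the mark of $v$ creates or destroys $O(1+\deg(v))$ hubs. The last claim follows from the Efron--Stein inequality, where the independent variables are the marks and, for each pair of vertices, the labelled edges that join it.
\end{proof}

\subsubsection*{Good lists:}
For $x,y\in\mathbb{R}^U$, write $x\cdot y=N^{-1}\sum_ix_iy_i$ and $|x|^2=x\cdot x$. For $x\in[-1,1]^U$ and $t\in\{1,2,3\}$, define the half-spaces
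\begin{align*}
A_t(x)=\{z\in\Omega:\ x\cdot z\ge|x|^2-t\delta\}.
\end{align*}
They are non-empty, since they contain a vector of signs of $x$.

\begin{definition}[Good list]\label{def:good}
For $\bar q\in\mathbb{R}$, the list $(\theta_j,i_j)_{j\le m}$ is {\em $\bar q$-good} if the following hold.
\begin{enumerate}[label=\textup{(G\arabic*)}]
\item\label{G1} For all $p\in[2/D^2,1]$, taking the expectation over $R_{1-p}$ only,
\[\E\big[\log W^{R_{1-p}}(\Omega)\big]\le\log W(\Omega)+\tfrac12\,pmw^2\bar q+k/D^2.\]
\item\label{G2} There is $x\in[-1,1]^U$ with $|x|^2\ge\bar q+8\delta$ and $W(A_1(x))\ge e^{-k/D^2}\,W(\Omega)$.
\item\label{G3} If $y$ is the mean vector of a distribution $\nu$ on $\Omega$ with $\nu\le e^{9wm}\lambda$, then
\[\tfrac1m\sum\nolimits_{j\le m}y_{i_j}^2\ge|y|^2-9\sqrt w.\]
\end{enumerate}
\end{definition}

We will use the following observation twice. If $|\theta|\le w$, then multiplying a distribution on $\Omega$ by $1+\theta z_i$ and normalising changes the mean of each spin by at most
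\begin{align}\label{eq:onefield}
w/(1-w)\le2w.
\end{align}

\section{The bound on the barrier - Proof of Theorem \ref{thm:Bar}}\label{sec:Bar}

\begin{theorem}\label{thm:Good}
There is $\delta\in(0,1/32]$ such that for any small enough admissible $w$, any $D\ge2$ and any $\alpha\le\alpha_0(w,D)$, there is $\bar q\ge-\delta$ for which the following is true:

For every large $n$ there is $n'$ with $n-\lceil\sqrt\alpha\,\varepsilon n\rceil\le n'\le n$ such that the list of main legs of $\G_{n'}$ is $\bar q$-good with probability at least $\delta$.
\end{theorem}

We prove Theorem \ref{thm:Good} in Section \ref{sec:Good}.

\begin{theorem}\label{thm:Build}
For any $\delta\in(0,1/32]$, any admissible $w\le w_0(\delta)$ and any $D\ge D_0(\delta,w)$, there are $c_1>0$ and $k_0$, depending only on $\delta,w,D$, such that the following is true:

Let $\bar q\ge-\delta$. On the event that $N\ge k\ge k_0$ and $\Pr[\text{the list is $\bar q$-good}\mid\cF]\ge\delta/2$, we have
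\begin{align*}
\E\big[\Barr_{M,r}(\widehat\mu)\mid\cF\big]&\ge c_1k, & \text{where } M=e^{c_1k},\ r=c_1k.
\end{align*}
\end{theorem}

We prove Theorem \ref{thm:Build} in Section \ref{sec:Build}. It is important that $c_1$ does not depend on $\alpha$.

\begin{proof}[Proof of Theorem \ref{thm:Bar}]
Choose $\delta,w,D$ so that both theorems apply. Let $\alpha$ be small, and let $\bar q$ and $n'$ be given by Theorem \ref{thm:Good}. In $\G_{n'}$, with probability at least $\delta/2$, the conditional probability of a good list given $\cF$ is at least $\delta/2$. Also, $N\ge k\ge\varepsilon n/2$ w.h.p. Put $r=c_1\varepsilon n/2$ and $M=e^r$. Theorem \ref{thm:Build} and Fact \ref{fact:Bar} give
\begin{align*}
\E\big[\Barr_{M,r}(\mu_{\G_{n'}})\big]\ge\delta c_1\varepsilon n/5.
\end{align*}
Adding $n-n'$ isolated vertices does not decrease the barrier, by Fact \ref{fact:Bar}(b). The resulting graph can be coupled with $\G_n$ so that they differ in at most $C(n-n')$ edges in expectation. By Fact \ref{fact:Bar}(a),
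\begin{align*}
\E\big[\Barr_{M,r}(\mu_{\G_n})\big]\ge\big(\delta c_1/5-C\sqrt\alpha\big)\,\varepsilon n.
\end{align*}
For small enough $\alpha$, the theorem follows with $c_0=\delta c_1\varepsilon/10$.
\end{proof}

\section{Construction of the traps - Proof of Theorem \ref{thm:Build}}\label{sec:Build}

Throughout this section we condition on $\cF$. Terms $o(1)$ tend to zero as $k\to\infty$, at a rate that depends only on $\delta,w,D$. Put
\begin{align*}
b=\delta/32,\qquad u=b^4/20.
\end{align*}
We take $w$ so small that $9\sqrt w+6w\le\delta$ and $w\le b\delta/32$. Then we take $D$ large in terms of $\delta$ and $w$.

\subsection{Stable assignments}
For $s\in\{\pm1\}^k$ and $A\subseteq\Omega$, let
\begin{align*}
W_s(A)=\sum\nolimits_{z\in A}\lambda(z)\prod_{v=1}^k\prod_{a=1}^D\big(1+\theta_{v,a}\,s_v\,z_{i_{v,a}}\big).
\end{align*}
This does not involve the spare legs. For the all-plus assignment $\mathbf 1$, we have $W_{\mathbf 1}=W$.

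\begin{definition}
The assignment $s$ is {\em stable} if there is $x=x(s)\in[-1,1]^U$ with $|x|^2\ge7\delta$ such that
\begin{align}
\sum\nolimits_{s':\ \dist(s,s')\le k/2}W_{s'}(A_3(x))&\le e^{2k/D}\cdot W_s(A_1(x)),\label{eq:S1}\\
\sum\nolimits_{s':\ uk<\dist(s,s')\le k/2}W_{s'}(A_3(x))&\le e^{-k}\cdot W_s(A_1(x)).\label{eq:S2}
\end{align}
\end{definition}

\begin{lemma}\label{lem:Flip}
Fix a $\bar q$-good list, a vector $x$ as in \ref{G2}, and an integer $f$ with $k/D^2\le f\le k/2$. Let $W'$ be defined like $W$, after changing the sign of $\theta_j$ on a uniformly random set of $fD$ indices. Then
\begin{align*}
\Pr\Big[W'(A_3(x))>e^{-\delta w^2fD/2}\cdot W(\Omega)\Big]\le\exp\big(-\delta^2w^2fD/1152\big).
\end{align*}
\end{lemma}

\begin{proof}
Let $A=A_3(x)$ and $p=2f/k$, so that $p\in[2/D^2,1]$ and $pm/2=fD$. For $t\in[0,1]$, treat the $m$ factors $1+\theta_jz_{i_j}$ independently as follows. With probability $1-p$ keep the factor. With probability $pt$ give $\theta_j$ a fresh uniform sign. With probability $p(1-t)$ omit the factor. Multiply the restriction of $\lambda$ to $A$ by the resulting factors. Let $\phi(t)$ be the expected logarithm of the total mass, let $\nu$ be the normalised measure, and let $y$ be its mean vector. Let $y^{(j)}$ be the mean vector when factor $j$ is omitted. Differentiating the product law of the $m$ choices, and then using \eqref{eq:onefield} and $\theta_j^2\ge w^2(1-2w)$, we get
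\begin{align}\label{eq:phiprime}
\phi'(t)=\frac p2\sum_{j\le m}\E\Big[\log\Big(1-\theta_j^2\big(y^{(j)}_{i_j}\big)^2\Big)\Big]\le-\frac{pw^2}{2}\sum_{j\le m}\E\big[y_{i_j}^2-6w\big].
\end{align}

Each factor lies in $[e^{-2w},e^{2w}]$. By \ref{G2}, we have $\lambda(A)\ge e^{-4wm-k/D^2}\ge e^{-5wm}$. Hence $\nu\le e^{9wm}\lambda$, and \ref{G3} applies. Since $\nu$ is supported on $A$, we also have
\begin{align*}
|y|^2\ge2\,x\cdot y-|x|^2\ge|x|^2-6\delta\ge\bar q+2\delta.
\end{align*}
Thus \eqref{eq:phiprime} gives $\phi'(t)\le-\frac12pmw^2(\bar q+\delta)$. Since $A\subseteq\Omega$, the right-hand side in \ref{G1} is an upper bound for $\phi(0)$. The terms with $\bar q$ cancel, and we obtain
\begin{align*}
\phi(1)\le\log W(\Omega)-\delta w^2fD+k/D^2.
\end{align*}

At $t=1$, each sign is changed independently with probability $p/2$. We can couple this with a uniform set of $fD$ changes so that the two sets differ in at most $\sqrt m$ indices in expectation. One sign change alters the logarithm of the mass by at most $\log\frac{1+w}{1-w}\le3w$. For large $k$ we have $3w\sqrt m\le f$. Consequently, for large $D$,
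\begin{align*}
\E[\log W'(A)]\le\log W(\Omega)-\delta w^2fD+2f\le\log W(\Omega)-\tfrac34\,\delta w^2fD.
\end{align*}
Reveal the $fD$ indices one at a time. Replacing one index by another changes $\log W'(A)$ by at most $6w$, so the Doob martingale has differences bounded by $6w$. Azuma's inequality, with deviation $\delta w^2fD/4$, proves the lemma.
\end{proof}

\begin{lemma}\label{lem:Stable}
With probability at least $\delta/6$ over the main legs, at least a $\delta/6$ fraction of the assignments in $\{\pm1\}^k$ are stable.
\end{lemma}

\begin{proof}
It suffices to show that each $s$ is stable with probability at least $\delta/3$. Replacing each $\theta_{v,a}$ by $s_v\theta_{v,a}$ preserves the law of the legs, so we may assume that $s=\mathbf 1$.

Condition on a good list, and choose $x$ as in \ref{G2}, as a function of the list. Note that $|x|^2\ge7\delta$. The legs are i.i.d. and listed in random order. So, given the list, their allocation to the hubs is uniformly random. Therefore, for a fixed $s'$ at distance $f$ from $\mathbf 1$, the measure $W_{s'}$ is distributed like $W'$ in Lemma \ref{lem:Flip}.

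For $k/D^2\le f\le k/2$, there are at most $(ek/f)^f\le(eD^2)^f$ such assignments $s'$. Take $D$ so large that $\delta^2w^2D/1152\ge2\log(eD^2)$. By a union bound, with probability $1-o(1)$ we have
\begin{align}\label{eq:shell}
\sum\nolimits_{s':\ \dist(\mathbf 1,s')=f}W_{s'}(A_3(x))&\le e^{-\delta w^2fD/4}\cdot W(\Omega) & \text{for all } k/D^2\le f\le k/2.
\end{align}
There are at most $(eD^2)^{k/D^2}$ assignments at distance less than $k/D^2$, and each of them satisfies $W_{s'}(\Omega)\le e^{3wk/D}W(\Omega)$. For large $D$, their total contribution is at most $e^{k/D}W(\Omega)$. So the sum in \eqref{eq:S1} is at most $2e^{k/D}W(\Omega)$. If also $u\ge1/D^2$ and $\delta w^2uD/4\ge3$, then \eqref{eq:shell} bounds the sum in \eqref{eq:S2} by $e^{-2k}W(\Omega)$. Finally, $W(\Omega)\le e^{k/D^2}W(A_1(x))$ by \ref{G2}. Both \eqref{eq:S1} and \eqref{eq:S2} follow, so $\mathbf 1$ is stable with probability at least $\delta/2-o(1)$.
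\end{proof}

\subsection{The spare legs}
From now on we also condition on the main legs, and we fix $x(s)$ for each stable $s$. Write $(\vartheta_v,\iota_v)=(\theta_{v,0},i_{v,0})$ for the spare legs, and let $\bar w=\E|\vartheta_v|\in[w/2,w]$. By \eqref{eq:hatmu}, the distribution $\widehat\mu$ is proportional to
\begin{align*}
\widehat W(s',z)=W_{s'}(\{z\})\prod\nolimits_{v\le k}(1+\vartheta_v\,s'_v\,z_{\iota_v}).
\end{align*}
For stable $s$, define
\begin{align*}
T_s=\{s':\dist(s,s')\le uk\}\times A_2(x(s)),\qquad B_s=\log\frac{\widehat W(T_s)}{\widehat W(\partial_{uk}T_s)}.
\end{align*}
Changing at most $uk$ coordinates of $z$ changes $x\cdot z$ by at most $2uk/N\le\delta$. Hence,
\begin{align}\label{eq:nbhd}
T_s\cup\partial_{uk}T_s\subseteq\{s':\dist(s,s')\le2uk\}\times A_3(x(s)).
\end{align}

\begin{lemma}\label{lem:Spare}
Let $\cS$ be a set of at least $2^ke^{-b^4k}$ stable assignments. With probability $1-o(1)$ over the spare legs, we have $\max_{s\in\cS}B_s\ge bw\delta k/16$.
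\end{lemma}

\begin{proof}
For $s\in\cS$ and $x=x(s)$, let $\E_s$ denote expectation under the planted law of the spare legs, which has density
\begin{align*}
\Lambda_s=\prod\nolimits_{v\le k}\big(1+b\,\sgn(\vartheta_v)\,s_v\,x_{\iota_v}\big)
\end{align*}
with respect to their true law. Under the planted law the legs are independent, and $\E_s[\vartheta_vz_{\iota_v}]=b\bar w\,s_v\,(x\cdot z)$ for every $z\in\Omega$.

The set $T_s$ contains $\{s\}\times A_1(x)$. Jensen's inequality and the bound $\log(1+t)\ge t-t^2$, for $|t|\le1/2$, give
\begin{align*}
\E_s\big[\log\widehat W(T_s)\big]\ge\log W_s(A_1(x))+kb\bar w\,(|x|^2-\delta)-kw^2.
\end{align*}
In the other direction,
\begin{align*}
\E_s\big[\widehat W(s',z)\big]\le W_{s'}(\{z\})\cdot\exp\Big(b\bar w\,(x\cdot z)\sum\nolimits_vs_vs'_v\Big).
\end{align*}
By \eqref{eq:nbhd}, each $(s',z)\in\partial_{uk}T_s$ has $z\in A_3(x)$ and $\dist(s,s')\le k/2$. Moreover, either $0\le x\cdot z\le|x|^2-2\delta$, or $\dist(s,s')>uk$. We use \eqref{eq:S1} in the first case and \eqref{eq:S2} in the second, and get
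\begin{align*}
\E_s\big[\widehat W(\partial_{uk}T_s)\big]\le W_s(A_1(x))\cdot\Big(e^{2k/D+kb\bar w(|x|^2-2\delta)}+e^{-k+kw}\Big).
\end{align*}
The second term in the bracket is smaller than the first. Another use of Jensen's inequality yields
\begin{align}\label{eq:planted}
\E_s[B_s]\ge k\,\big(bw\delta/2-w^2-2/D\big)-\log2.
\end{align}

We now remove the planting. Let $B=\max_{s\in\cS}B_s$ and $\Lambda=|\cS|^{-1}\sum_{s\in\cS}\Lambda_s$. We have
\begin{align*}
\E[\Lambda_s\Lambda_{s'}]=\prod\nolimits_v\big(1+b^2s_vs'_v\,(x(s)\cdot x(s'))\big)\le\exp\Big(b^2\,\Big|\sum\nolimits_vs_vs'_v\Big|\Big).
\end{align*}
The average of the right-hand side over all $s,s'\in\{\pm1\}^k$ is at most $2e^{b^4k/2}$. Hence, $\E[\Lambda^2]\le2e^{5b^4k/2}\le e^{3b^4k}$.

Replacing one spare leg changes $B$ by at most $6w$. The method of bounded differences \cite{McD} gives $\E[e^{t(B-\E B)}]\le\exp(9t^2w^2k/2)$ for all real $t$. By the Jensen and Cauchy--Schwarz inequalities, for $t>0$,
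\begin{align*}
t\,\big(\E[\Lambda B]-\E[B]\big)\le\log\E\big[\Lambda e^{t(B-\E B)}\big]\le\tfrac32\,b^4k+9t^2w^2k.
\end{align*}
The choice $t=b^2/(2w)$ gives $\E[B]\ge\E[\Lambda B]-8b^2wk$. Since $B\ge B_s$, the bound \eqref{eq:planted} applies to $\E[\Lambda B]$ as well. Recall that $8b=\delta/4$ and $w\le b\delta/32$. For large $D$ and $k$, we conclude that $\E[B]\ge bw\delta k/8$. The lemma follows from the same concentration bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Build}]
Assume that the event in Lemma \ref{lem:Stable} holds. Let $k'=\lfloor b^4k\rfloor$. For $a\in\{\pm1\}^{k'}$, let $\cS_a$ be the set of stable assignments whose first $k'$ coordinates equal $a$. At least a $\delta/12$ fraction of the prefixes $a$ satisfy
\begin{align*}
|\cS_a|\ge(\delta/12)\,2^{k-k'}\ge2^ke^{-b^4k}.
\end{align*}
A Hamming ball of radius $k'/4$ contains at most an $e^{-k'/8}$ fraction of $\{\pm1\}^{k'}$. So we can greedily choose at least $(\delta/12)e^{k'/8}$ of these prefixes with pairwise distances greater than $k'/4\ge4uk$.

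By Lemma \ref{lem:Spare} and Markov's inequality, with probability at least $1/2$, at least half of the chosen sets $\cS_a$ contain an assignment $s$ with $B_s\ge bw\delta k/16$. Pick one such $s$ from each of them. By \eqref{eq:nbhd}, the corresponding sets $T_s\cup\partial_{uk}T_s$ are disjoint. Overall, with probability at least $\delta/12$,
\begin{align*}
\Barr_{M,uk}(\widehat\mu)&\ge bw\delta k/16, & \text{where } M=(\delta/24)\,e^{k'/8}.
\end{align*}
The barrier is non-negative and monotone, so the theorem follows for small enough $c_1$.
\end{proof}

\section{Existence of good lists - Proof of Theorem \ref{thm:Good}}\label{sec:Good}

Let $\pi$ be a probability measure on $[0,1]$. Let $X,X',X_1,X_2,\ldots$ have law $\pi$, let $\theta,\theta^{(1)},\theta^{(2)},\ldots$ be copies of $\tanh(\beta J)$, and let $\Gamma\sim\Po(d)$, all independent. The {\em replica symmetric functional} is
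\begin{align}\label{eq:RS}
\cP(\pi)=\E[\log S]-\frac d2\,\E\big[\log(1+\theta XX')\big],\qquad S=\frac12\sum_{\sigma=\pm1}\prod_{j\le\Gamma}\big(1+\sigma\,\theta^{(j)}X_j\big).
\end{align}
Let $\cP_*=\inf_\pi\cP(\pi)$. For a distribution $\nu$ on $\Omega$ with mean vector $y$, let
\begin{align*}
q(\nu)=|y|^2,\qquad\chi(\nu)=N^{-2}\sum\nolimits_{i,i'\in U}\Cov_\nu(z_i,z_{i'})^2.
\end{align*}
Both lie in $[0,1]$, and we set them to zero if $U$ is empty. We use three results, which we prove in Sections \ref{sec:Gap}, \ref{sec:Cavity} and \ref{sec:Limit}.

\begin{proposition}\label{prop:Gap}
There is $g>0$ such that $\E[\log Z(\G_n)]\le(\cP_*-g)\,n$ for all $n$.
\end{proposition}

\begin{proposition}\label{prop:Cavity}
There is $C_0>0$, independent of $w$, $D$ and $\alpha$, such that, uniformly in $\rho\in[0,1]$,
\begin{align*}
F_{n+1}(\rho)-F_n(\rho)\ge\cP_*-g/4-C_0\,\E[\chi(\mu_\rho)]-C\alpha-o(1).
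\end{align*}
Here $\mu_\rho$ is the pinned model on $\G_n$.
\end{proposition}

\begin{proposition}\label{prop:Limit}
For $\alpha\le1/(2D+2)$, there is a concave function $\psi$ on $[0,1]$ such that
\begin{align*}
\limsup_{n\to\infty}\ \sup_{\rho\in[0,1]}\big|F_n(\rho)/n-\psi(\rho)\big|\le C\alpha\varepsilon.
\end{align*}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:Good}]
Let $\delta=\min\{1/32,\ g/(32C_0)\}$ and $\gamma=\sqrt\alpha$. Define $\bar q$ by
\begin{align}\label{eq:qbar}
\psi(1-\gamma)-\psi(1)=\tfrac12\,\gamma\varepsilon Dw^2\,\bar q.
\end{align}
Let $n_0=n-\lceil\gamma\varepsilon n\rceil$. Choose $n'$ uniformly from $\{n_0,\ldots,n-1\}$ and, independently, choose $\rho$ uniformly from $[1-\gamma,1]$. We write $\overline\E$ for expectation over $n'$, $\rho$ and the pinned model on $\G_{n'}$.

\smallskip\noindent{\em The choice of $n'$.}
By Lemma \ref{lem:Lip} and Propositions \ref{prop:Gap} and \ref{prop:Limit}, we have $\psi\le\cP_*-g+C\alpha$ on $[0,1]$. Proposition \ref{prop:Limit} also gives
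\begin{align*}
\frac{F_n(\rho)-F_{n_0}(\rho)}{n-n_0}\le\psi(\rho)+\frac{C\alpha\varepsilon}{\gamma\varepsilon}+o(1)\le\cP_*-g+C\gamma+o(1).
\end{align*}
Compare this with the average of Proposition \ref{prop:Cavity} over $n'$ and $\rho$. For small $\alpha$ and large $n$, we get
\begin{align}\label{eq:chi}
\overline\E[\chi(\mu_\rho)]\ge g/(2C_0)\ge16\delta.
\end{align}

Next, let $y^{(j)}$ be the mean vector of $\mu_\rho$ when leg $j$ is made inactive. Given $\cF$, it is independent of $(\theta_j,i_j)$. By Fact \ref{fact:legs} and \eqref{eq:onefield},
\begin{align*}
F_{n'}'(\rho)=\E\Big[\sum\nolimits_{j\le m}\log\big(1+\theta_jy^{(j)}_{i_j}\big)\Big]=-\tfrac12\,w^2\,\E\big[m\,\big(q(\mu_\rho)+O(w)\big)\big],
\end{align*}
with an absolute constant in $O(w)$. Integrate over $[1-\gamma,1]$, and recall that $m/n'\to D\varepsilon$ in $L^1$. From Proposition \ref{prop:Limit} and \eqref{eq:qbar}, we obtain
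\begin{align}\label{eq:q}
\big|\,\overline\E[q(\mu_\rho)]-\bar q\,\big|\le O(w)+C\gamma+o(1)\le\delta,
\end{align}
provided that $w$, and then $\alpha$, are small. In particular, $-\delta\le\bar q\le1+\delta$.

By \eqref{eq:chi} and \eqref{eq:q}, we can fix $n'$ and $\rho$ such that $q(\mu_\rho)+\chi(\mu_\rho)-\bar q$ has expectation at least $15\delta$. This variable is at most $3$. Hence, with probability at least $2\delta$,
\begin{align}\label{eq:gapevent}
q(\mu_\rho)+\chi(\mu_\rho)\ge\bar q+9\delta.
\end{align}
We show that \ref{G2} holds w.h.p. on this event, and that \ref{G1} and \ref{G3} hold w.h.p. This proves the theorem.

\smallskip\noindent{\em Property \ref{G2}.}
Assume \eqref{eq:gapevent}. Choose $i\in U$ with $N^{-1}\sum_{i'}\Cov(z_i,z_{i'})^2\ge\chi(\mu_\rho)$, where covariances refer to $\mu_\rho$. Let $p_\pm=\mu_\rho(z_i=\pm1)$, and let $x^\pm$ be the conditional mean vectors. Since $\Cov(z_i,z_{i'})^2\le\Var(\E[z_{i'}\mid z_i])$, we have
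\begin{align*}
p_+|x^+|^2+p_-|x^-|^2\ge q(\mu_\rho)+\chi(\mu_\rho)\ge\bar q+9\delta.
\end{align*}
Therefore, one of the two outcomes has probability at least $\delta$ and a mean vector $x$ with $|x|^2\ge\bar q+8\delta$. Given this outcome, $x\cdot z$ has mean $|x|^2$ and is at most $1$. So it is at least $|x|^2-\delta$ with probability at least $\delta/2$. It follows that $\mu_\rho(A_1(x))\ge\delta^2/2$. W.h.p., at most $2\gamma m$ main legs are inactive. In that case, for small $\alpha$,
\begin{align*}
W(A_1(x))/W(\Omega)\ge(\delta^2/2)\,e^{-8w\gamma m}\ge e^{-k/D^2}.
\end{align*}

\smallskip\noindent{\em Property \ref{G1}.}
For $t\in[0,1]$, let $\Phi(t)$ be the expectation of $\log Z_t$ over $R_t$ only. This function is $Cn$-Lipschitz in $t$. It has mean $F_{n'}(t)$, and its variance is at most $Cn$ by Lemma \ref{lem:Lip}. Apply Chebyshev's inequality on a finite grid, together with Proposition \ref{prop:Limit}. W.h.p., we get $\sup_t|\Phi(t)-n'\psi(t)|\le C\alpha\varepsilon n$. For $p\ge\gamma$, concavity and \eqref{eq:qbar} imply that $\psi(1-p)-\psi(1)\le\frac12p\varepsilon Dw^2\bar q$. Hence, w.h.p.,
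\begin{align*}
\Phi(1-p)-\Phi(1)&\le\tfrac12\,pmw^2\bar q+C\alpha k & \text{for all } p\in[\gamma,1].
\end{align*}
The term $\log Z(\G_{n'}^-)$ cancels on the left. For small $\alpha$, this gives \ref{G1}.

\smallskip\noindent{\em Property \ref{G3}.}
Let $t=4\sqrt w$ and $H(z,z')=\sum_{j\le m}(z\cdot z'-z_{i_j}z'_{i_j})$. Given $\cF$, Hoeffding's lemma yields $\E[e^{tH(z,z')}]\le e^{t^2m/2}$ for all $z,z'$. By Markov's inequality, w.h.p. we have $\int e^{tH}\,d\lambda^{\otimes2}\le e^{t^2m}$. On this event, every distribution $\nu\le e^{9wm}\lambda$, with mean vector $y$, satisfies
\begin{align*}
t\Big(m|y|^2-\sum\nolimits_jy_{i_j}^2\Big)=\int tH\,d\nu^{\otimes2}\le\log\int e^{tH}\,d\nu^{\otimes2}\le18wm+t^2m.
\end{align*}
Dividing by $tm$ gives \ref{G3}.
\end{proof}

\section{The replica symmetric bound is not tight - Proof of Proposition \ref{prop:Gap}}\label{sec:Gap}

The failure of replica symmetry is a classical prediction, see \cite{MP}. As Toninelli \cite{Ton} does for the SK model, we perturb the best replica symmetric bound into a one-step bound.

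The absolute value of $\log S$ is at most the sum of the $\Gamma$ numbers $-\log(1-|\theta^{(j)}|)$, and this sum has a finite second moment. So $\cP$ is weakly continuous. By compactness it has a minimiser, which we denote by $\pi$.

\subsubsection*{The minimiser is not trivial:}
This step goes back to \cite{GT}. Suppose that $X=a$ is a constant, and let $\kappa=d\,\E[\theta^2]$. Our assumption $\beta>\brec$ says that $\kappa>1$. We have $\E[S\mid\Gamma]=1$ and $S=1+a^2\sum_{i<j}\theta^{(i)}\theta^{(j)}+O(a^4)$. For $a\le1/2$, the first six derivatives of $\log S$ in $a$ are at most exponential in $\Gamma$. Taylor's theorem shows that the value of $\cP$ is
\begin{align*}
-\frac{a^4}{2}\,\E\binom\Gamma2\,\E[\theta^2]^2+\frac{da^4}{4}\,\E[\theta^2]+O(a^6)=\frac{a^4}{4}\,\kappa(1-\kappa)+O(a^6).
\end{align*}
This is zero for $a=0$ and negative for small $a>0$. Hence, $\pi$ is not the point mass at $0$.

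\subsubsection*{The minimiser is a fixed point:}
In the notation of \eqref{eq:RS}, let
\begin{align*}
Y=\frac1{2S}\sum_{\sigma=\pm1}\sigma\prod_{j\le\Gamma}\big(1+\sigma\,\theta^{(j)}X_j\big)\in(-1,1),
\end{align*}
and let $\pi^+$ be the law of $|Y|$. An additional factor $1+\sigma\theta x$ in the product multiplies $S$ by $1+\theta xY$. For finite signed measures $\xi,\xi'$ on $[0,1]$, define
\begin{align*}
Q(\xi,\xi')=-\iint\E\big[\log(1+\theta xx')\big]\,d\xi(x)\,d\xi'(x')=\sum_{l\ge1}\frac{\E[\theta^{2l}]}{2l}\int x^{2l}\,d\xi\int x^{2l}\,d\xi'.
\end{align*}
Using $j\Pr[\Gamma=j]=d\Pr[\Gamma=j-1]$, we find
\begin{align*}
\frac{d}{dt}\,\cP\big(\pi+t(\pi^+-\pi)\big)\Big|_{t=0}=-d\,Q(\pi^+-\pi,\pi^+)+d\,Q(\pi^+-\pi,\pi)=-d\,Q(\pi^+-\pi,\pi^+-\pi).
\end{align*}
By minimality, this is non-negative. So $\pi^+$ and $\pi$ have the same even moments, which implies $\pi^+=\pi$. In particular, $X<1$ almost surely.

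\subsubsection*{The one-step bound:}
Let $\tau,\tau',\tau_1,\tau_2,\ldots$ be independent uniform signs, and let $\E_\tau$ denote expectation over these signs only. Let $S_\tau$ be obtained from $S$ by replacing each $X_j$ with $\tau_jX_j$. The one-step bound of Panchenko and Talagrand \cite[Theorem 3]{PT}, see also \cite{FL}, gives, for all $n$ and all $\zeta\in(0,1)$,
\begin{align}\label{eq:1RSB}
\frac1n\,\E[\log Z(\G_n)]\le\frac1\zeta\,\E\log\E_\tau\big[S_\tau^{\,\zeta}\big]-\frac d{2\zeta}\,\E\log\E_\tau\big[(1+\tau\tau'\theta XX')^\zeta\big].
\end{align}
This is their theorem for $\Po(dn/2)$ pair interactions $1+\theta\sigma\sigma'$ with symmetric $\theta$ and zero field, where the random law of a cavity field is uniform on $\{\pm\artanh X\}$.

For a function $f$ of the signs, $\zeta^{-2}(\log\E_\tau[e^{\zeta f}]-\zeta\,\E_\tau[f])$ lies in $[0,\|f\|_\infty^2/2]$ and tends to $\Var_\tau(f)/2$ as $\zeta\to0$. By dominated convergence and the symmetry of the couplings, the right-hand side of \eqref{eq:1RSB} equals
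\begin{align}\label{eq:expand}
\cP_*+\frac\zeta2\Big(\E\big[\Var_\tau(\log S_\tau)\big]-\frac d2\,\E\big[\artanh^2(\theta XX')\big]\Big)+o(\zeta).
\end{align}
It remains to show that the expression in the large brackets is negative.

The function $f(\tau)=\log S_\tau$ is even. Thus its Fourier--Walsh coefficients $\hat f(A)$ vanish when $|A|$ is odd, and
\begin{align}\label{eq:Fourier}
2\,\Var_\tau(f)+2\sum_{|A|=4}\hat f(A)^2\le\sum_A|A|\,\hat f(A)^2=\sum_{j\le\Gamma}\E_\tau\big[\artanh^2\big(\theta^{(j)}X_jY_j\big)\big].
\end{align}
Here $Y_j$ is defined like $Y$, from the signed factors other than the $j$-th one. The equality holds because changing $\tau_j$ changes $f$ by $\pm2\artanh(\theta^{(j)}X_jY_j)$. Since $\pi^+=\pi$, the right-hand side of \eqref{eq:Fourier} has expectation $d\,\E[\artanh^2(\theta XX')]$.

Finally, we show that the coefficients with $|A|=4$ are not almost surely zero. Up to an additive constant, $f(\tau)=\log\cosh(\sum_j\tau_ja_j)$, where $a_j=\artanh(\theta^{(j)}X_j)$. If $\Gamma=4$ and all $|a_j|$ equal some $a>0$, then
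\begin{align*}
|\hat f(\{1,2,3,4\})|=\tfrac18\,\big(4\log\cosh(2a)-\log\cosh(4a)\big)>0,
\end{align*}
because $\cosh(4a)=2\cosh^2(2a)-1<\cosh^4(2a)$. As $\pi$ is not trivial, the law of $|a_1|$ has a point $a>0$ in its support. By continuity, the coefficient is non-zero with positive probability. Hence \eqref{eq:expand} is smaller than $\cP_*$ for small $\zeta$, and Proposition \ref{prop:Gap} follows. \hfill$\Box$

\section{The cavity step - Proof of Proposition \ref{prop:Cavity}}\label{sec:Cavity}

We use the scheme of Aizenman, Sims and Starr \cite{ASS}. Let $\G'$ be the marked multigraph on $V_n$ with $\Po(dn^2/(2n+2))$ uniform edges. We obtain $\G_n$ from it by adding $\Po(dn/(2n+2))$ uniform edges. We obtain $\G_{n+1}$ from it by adding a new vertex, with $\Po(dn/(n+1))$ edges to uniform vertices of $V_n$ and $\Po(d/(2n+2))$ loops. Let $\nu$ be the distribution $\mu_\rho$ for $\G'$, and let $\langle\cdot\rangle$ denote averages under $\nu$. The laws of $\G'$ and $\G_n$ are at total variation distance $o(1)$, so $\E[\chi(\nu)]=\E[\chi(\mu_\rho)]+o(1)$.

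If the new vertex and all endpoints of the new edges are unmarked, then the hubs and their legs do not change. Given the total number $\Gamma'$ of new edges, this fails with probability at most $(2\Gamma'+1)\alpha$. By Lemma \ref{lem:Lip}, the failure contributes at most $C\alpha$ to the expected changes of $\log Z_\rho$. It follows that, up to an error of $C\alpha+o(1)$, the difference $F_{n+1}(\rho)-F_n(\rho)$ equals
\begin{align}\label{eq:ASS}
\E\log\Big\langle\frac12\sum_{\sigma=\pm1}\prod_{j\le\Gamma}\big(1+\sigma\,\theta^{(j)}z_{v_j}\big)\Big\rangle-\E\log\Big\langle\prod_{j\le\Gamma''}\big(1+\theta^{(j)}z_{v_j}z_{v'_j}\big)\Big\rangle.
\end{align}
Here $\Gamma\sim\Po(d)$, $\Gamma''\sim\Po(d/2)$, and the vertices $v_j,v_j'$ are independent and uniform in $U$.

Small pairwise correlations imply small correlations of every fixed order, cf. \cite{BC}. Specifically, for any function $f$ with $|f|\le1$, the sum $\sum_i\Cov_\nu(z_i,f)^2$ is at most the operator norm of the covariance matrix of $\nu$. That norm is at most the Frobenius norm $N\chi(\nu)^{1/2}$. By induction on $r$, averaging over $v_1,\ldots,v_r$, we get
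\begin{align}\label{eq:factor}
\E\,\big|\langle z_{v_1}\cdots z_{v_r}\rangle-\langle z_{v_1}\rangle\cdots\langle z_{v_r}\rangle\big|\le r\,\chi(\nu)^{1/4}.
\end{align}

Replace each spin in \eqref{eq:ASS} by its mean under $\nu$. Since the couplings are symmetric, the resulting expression is $\E[\cP(\pi_\nu)]\ge\cP_*$, where $\pi_\nu$ is the empirical distribution of the numbers $|\langle z_i\rangle|$.

To bound the error of this replacement, consider for each of the two terms the event that it has at most $K$ factors, all with $1-|\theta^{(j)}|\ge1/K$. Each logarithm is dominated by the integrable sum of the numbers $-\log(1-|\theta^{(j)}|)$. So we can choose $K$, depending only on $d$, $\beta$ and the law of $J$, such that the complementary events contribute at most $g/8$ in total. On the events themselves, the arguments of the logarithms are at least $K^{-K}$. Expanding the products and using \eqref{eq:factor}, we bound the remaining error by
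\begin{align*}
K'\,\E\big[\chi(\nu)^{1/4}\big]\le g/8+C_0\,\E[\chi(\nu)],
\end{align*}
where $K'$ and $C_0$ depend only on $K$ and $g$. Proposition \ref{prop:Cavity} follows. \hfill$\Box$

\section{Convergence and concavity - Proof of Proposition \ref{prop:Limit}}\label{sec:Limit}

We approximate the pinned model by a configuration model with two colours of edges. For this model we use the interpolation method of Bayati, Gamarnik and Tetali \cite{BGT}, in the form that Salez \cite{Salez} developed for prescribed degrees. We include the argument, since we need colours and pinned spins.

\subsection{A configuration model with two colours}
For each of two colours, fix a symmetric law for $\theta$ on $(-1,1)$, under which $\log(1-|\theta|)$ is integrable. The {\em type} of a vertex specifies its number of half-edges of each colour. It also specifies whether its spin is uniform in $\{\pm1\}$, fixed to $1$, or fixed to $0$. Let $\mathbf a$ be a finitely supported vector that gives the number of vertices of each type. Pair the half-edges of each colour uniformly at random, leaving one out if their number is odd. Give each edge an independent coupling from the law of its colour. Let $Z$ be the average of $\prod_{e=\{u,v\}}(1+\theta_e\sigma_u\sigma_v)$ over the spins, and let $\Psi(\mathbf a)=\E[\log Z]$. Write $\|\cdot\|$ for the $\ell^1$ norm in which each type is weighted by its degree. In this subsection, the constants in $O(\cdot)$ depend on the two laws.

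\begin{lemma}\label{lem:Interp}
For all $\mathbf a,\mathbf a'$, we have
\begin{align*}
|\Psi(\mathbf a)-\Psi(\mathbf a')|=O(\|\mathbf a-\mathbf a'\|)\qquad\text{and}\qquad\Psi(\mathbf a+\mathbf a')\ge\Psi(\mathbf a)+\Psi(\mathbf a')-O\big(\|\mathbf a+\mathbf a'\|^{3/4}\big).
\end{align*}
\end{lemma}

\begin{proof}
Uniform pairings of two sets that differ in one half-edge can be coupled so that they differ in at most two edges. One edge changes $\E[\log Z]$ by $O(1)$, and isolated vertices do not affect $Z$. This proves the first claim.

For the second claim, let $V_1,V_2$ be the two vertex sets, and let $H=\|\mathbf a+\mathbf a'\|$. We treat the colours one after the other. Thus, fix the edges of one colour. It suffices to show that pairing the other colour separately within $V_1$ and $V_2$, instead of jointly, raises $\E[\log Z]$ by at most $O(H^{3/4})$. Let $H_1,H_2$ be the numbers of half-edges of this colour on the two sides. By the coupling above, we may assume that $H_1,H_2\ge H^{3/4}$ and that $H$ is large.

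For $\xi=(\xi_1,\xi_2,\xi_3)$, let $\Theta(\xi)$ be the value of $\E[\log Z]$ for a uniform partial pairing with $\xi_1$ edges inside $V_1$, $\xi_2$ edges inside $V_2$, and $\xi_3$ edges across. Such a pairing can be generated edge by edge, in any prescribed order of the three kinds, each edge being uniform among the available ones of its kind. Hence $\Theta$ is $O(1)$-Lipschitz. Extend it to an $O(1)$-Lipschitz function on $\mathbb{Z}^3$.

Let $p=H_1/(H_1+H_2)$ and $T=\lfloor(1-H^{-1/4})(H_1+H_2)/2\rfloor$. For $0\le t\le T$, let $\xi^{t}$ count the kinds of $T$ independent steps. The first $t$ steps have probabilities $(p,1-p,0)$, and the others have probabilities $(p^2,(1-p)^2,2p(1-p))$. In the joint pairing, the three counts have variance $O(H)$, and their means are within $O(H^{3/4})$ of $\E[\xi^0]$. So the joint pairing has value $\E[\Theta(\xi^0)]+O(H^{3/4})$. Similarly, the separate pairings have value $\E[\Theta(\xi^T)]+O(H^{3/4})$.

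To compare $\xi^t$ and $\xi^{t+1}$, perform their $T-1$ common steps first. Under both laws, a step uses on average $2p$ half-edges of $V_1$ and $2(1-p)$ half-edges of $V_2$. By the Chernoff bound, with probability $1-O(H^{-2})$, at least $\sqrt H/2$ half-edges remain on each side. In the resulting graph, with Gibbs average $\langle\cdot\rangle$, a new edge $\{u,v\}$ changes the expectation of $\log Z$ by $-K(u,v)$, where
\begin{align*}
K(u,v)=\sum\nolimits_{l\ge1}\frac{\E[\theta^{2l}]}{2l}\,\langle\sigma_u\sigma_v\rangle^{2l}.
\end{align*}
The kernel $K$ is bounded, and it is positive semidefinite by the Schur product theorem. Let $K_{ij}$ be its average over two independent uniform remaining half-edges of $V_i$ and $V_j$. Sampling without replacement changes these averages by $O(H^{-1/2})$. Up to this error, the last step of $\xi^t$ exceeds the last step of $\xi^{t+1}$ in value by
\begin{align*}
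p(1-p)\,(K_{11}+K_{22}-2K_{12})\ge0.
\end{align*}
Summing over $t$ gives $\E[\Theta(\xi^0)]\ge\E[\Theta(\xi^T)]-O(\sqrt H)$, which completes the proof.
\end{proof}

\subsection{Reduction to the configuration model}
Suppress all marked vertices of degree $2$ in $\G_n$. That is, replace each maximal path through such vertices by one edge, whose coupling is the product of the $\theta_e$ along the path. Discard the cycles that consist only of such vertices. Their expected number is $O(1)$. By \eqref{eq:series}, the only effect on the partition function comes from these cycles, and it changes the expected logarithm by $O(1)$.

Call an edge of the new graph {\em weak} if its path has exactly $L$ edges, all with $|\theta_e|\in I$. Call it {\em ordinary} otherwise. A {\em candidate} is a marked vertex of degree $D+1$ whose edges are all weak. The hubs are exactly the candidates all of whose neighbours in the new graph are unmarked.

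Let $F_n^\circ(\rho)$ be defined like $F_n(\rho)$, but with all candidates pinned. Explicitly, we split each candidate into $D+1$ vertices of degree one. One of them, chosen uniformly, has its spin fixed to $0$. Each of the others independently has its spin fixed to $1$ with probability $\rho$, and to $0$ otherwise.

Given the marks and the degrees, $\G_n$ is a uniform pairing of its half-edges. The number of pairings that produce a given suppressed pairing, with given path lengths, depends only on the sum of these lengths. Hence, the suppressed pairing is uniform, and the lengths are exchangeable and independent of it. By local convergence, their empirical distribution tends in probability to a fixed law. It is a probability law because the mean length is bounded. So, after redrawing $o(n)$ of the paths in expectation, we may assume that the lengths are i.i.d. from this law. This changes $F_n^\circ(\rho)$, and the expected numbers of hubs and candidates, by $o(n)$.

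Now each edge is weak independently, with a fixed probability. Given the colours of the half-edges, the weak and the ordinary pairings are uniform and independent. The couplings are independent, with one symmetric law for each colour. The integrability condition holds since the absolute value of a product of couplings is at most that of its first factor.

The limiting fraction of weak half-edges that belong to marked vertices is at most $\alpha$. So the limiting fraction of candidates that are not hubs is at most $(D+1)\alpha\le1/2$. Their expected number is therefore at most $2(D+1)\alpha\varepsilon n+o(n)$. Pinning one of them changes only $D+1$ factors, each of which lies in $[1-w,1+w]$. Hence,
\begin{align}\label{eq:candidates}
|F_n(\rho)-F_n^\circ(\rho)|\le C\alpha\varepsilon n+o(n).
\end{align}

After we split the candidates, we have the model of Lemma \ref{lem:Interp} with a random type vector $\mathbf a_n$. By the law of large numbers, $\E\|\mathbf a_n-n\mathbf p_\rho\|=o(n)$ for a deterministic vector $\mathbf p_\rho$. This vector is affine in $\rho$, and its entries have Poisson tails in the degree. In particular, rounding each entry down gives $\|n\mathbf p_\rho-\lfloor n\mathbf p_\rho\rfloor\|=O(\sqrt n)$. Let $\Psi_n(\rho)=\Psi(\lfloor n\mathbf p_\rho\rfloor)$. Lemma \ref{lem:Interp} gives $F_n^\circ(\rho)=\Psi_n(\rho)+o(n)$ and $\Psi_n(\rho)=O(n)$, as well as
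\begin{align*}
\Psi_{n_1+n_2}\Big(\frac{n_1\rho_1+n_2\rho_2}{n_1+n_2}\Big)\ge\Psi_{n_1}(\rho_1)+\Psi_{n_2}(\rho_2)-O\big((n_1+n_2)^{3/4}\big).
\end{align*}
For $\rho_1=\rho_2$, the sequence is superadditive up to an error $O(n^{3/4})$. By the theorem of de Bruijn and Erd\H{o}s \cite{dBE}, the limit $\psi(\rho)=\lim_n\Psi_n(\rho)/n$ exists. For $n_1=n_2$, the inequality shows that $\psi$ is midpoint concave. The functions $F_n^\circ/n$ and $F_n/n$ are Lipschitz in $\rho$, uniformly in $n$. Hence, $\psi$ is continuous and concave, and all the estimates are uniform in $\rho$. Together with \eqref{eq:candidates}, this proves Proposition \ref{prop:Limit}. \hfill$\Box$

\end{document}
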